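# Stability in depth zero for all p-adic groups that split over an unramified extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive $p$-adic group that splits over an unramified extension, with $p$ large. We prove that the depth-zero discrete series of $G(F)$ fall into finite nonempty packets indexed by the tame discrete Langlands parameters. Each packet supports exactly one stable virtual character up to a scalar, and these characters form a basis of the stable elliptic virtual characters of depth zero. We deduce that Lusztig's discrete unipotent $L$-packets of the split adjoint exceptional groups are stable.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with residue field $\mathbb F_q$, absolute Galois group $\Gamma$ and Weil group $W_F$. All $F$-groups below are connected reductive and split over an unramified extension. *Unramified* means in addition quasi-split. The phrase "$p$ is large" means that $p$ exceeds a bound depending only on the based root datum of $G$ with its Frobenius action and on the ramification index of $F/\mathbb Q_p$. We assume this throughout.

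### Previous results

Mœglin [M03], extending [MW03], treated $SO(2n+1)$ and its inner form for large $p$. She sorted explicit depth-zero functions into stable, semi-stable and unstable ones. Assuming a conjecture on parahoric restriction, she deduced that each depth-zero discrete packet supports a unique stable character up to a scalar.

The following has been proved since.

- For classical groups, the statement about packets holds in every depth, by twisted endoscopy [A13, M14]. For $G_2$, see [G2].
- For general groups and large $p$, stability is known for packets whose parameter is trivial on $SL_2(\mathbb C)$: see [DR, KV] for regular depth-zero parameters and [FKS] beyond that case. Fu [Fu25] constructs stable combinations for elliptic Fargues–Scholze parameters.
- Waldspurger [W] proved that depth zero is compatible with endoscopy.
- Hansen [Ha] proved that decomposition by Fargues–Scholze parameters preserves stability.

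For general groups, these results do not say how many stable characters a Fargues–Scholze fibre supports. Nor do they show that the parameter of a discrete series representation comes from a discrete Langlands parameter. We settle both questions in depth zero.

### New results

Let $\Phi_2(G)$ be the set of $\hat G$-classes of bounded discrete parameters $\varphi:W_F\times SL_2(\mathbb C)\to{}^LG$ that are tame, that is, trivial on wild inertia. Put
$$\lambda_\varphi(w)=\varphi\big(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\big).$$
As is well known, a bounded $\varphi$ is determined by $\lambda_\varphi$. Write $\operatorname{FS}(\pi)$ for the semisimple parameter of [FS]. Normalize formal degrees by $d(\mathrm{St})=1$, and put $\varepsilon_G=(-1)^{\operatorname{rank}_FG_{\rm der}}$. Define
$$\Pi_\varphi=\{\pi\text{ a depth-zero discrete series}:\operatorname{FS}(\pi)=\lambda_\varphi\},\qquad S_\varphi=S^G_\varphi=\sum_{\pi\in\Pi_\varphi}d(\pi)\Theta_\pi .$$
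Call a class function *unstable* if its sum over the conjugacy classes in each strongly regular elliptic stable class is zero.

**Theorem A.**

1. The sets $\Pi_\varphi$, for $\varphi\in\Phi_2(G)$, are finite and nonempty. They partition the depth-zero discrete series of $G(F)$.
2. The $S_\varphi$ form a basis of the space of stable elliptic tempered virtual characters of depth zero.
3. A combination $\sum_{\pi\in\Pi_\varphi}a_\pi\Theta_\pi$ is stable if and only if it is a multiple of $S_\varphi$. It is unstable if and only if $\sum a_\pi d(\pi)=0$.
4. Let $G^*$ be the quasi-split inner form of $G$. Then $\varepsilon_GS^G_\varphi$ and $\varepsilon_{G^*}S_\varphi^{G^*}$ agree at corresponding strongly regular elements.

Let $A_G$ be the maximal split central torus of $G$, and let $Z_\varphi$ be the centralizer of $\varphi$ in $\hat G$. Let $\mathcal P(G)$ be the set of $\hat G$-classes of pairs $(\varphi,s)$, where $\varphi$ is a tame parameter and $s\in Z_\varphi$ is semisimple with finite centralizer in $Z_\varphi$. We view $b\in H^1(F,G)$ as a character of $Z(\hat G)^\Gamma$, and write $G_b$ for the pure inner form.

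**Theorem B.** Let $G$ be unramified with connected centre and $A_G=1$, for instance adjoint. The direct sum over $b\in H^1(F,G)$ of the spaces of depth-zero elliptic tempered virtual characters of $G_b(F)$ has a basis $\Theta_{\varphi,s}$ indexed by $\mathcal P(G)$. The basis consists of endoscopic transfers of the characters $S_\varphi$ of endoscopic groups.

- If $s$ is central, the $b$-component of $\Theta_{\varphi,s}$ is stable and equals $b(s)$ times the transfer of $S_\varphi^G$.
- If $s$ is not central, every component is unstable.

Passing to pseudo-coefficients gives a basis of depth-zero cuspidal functions. For $SO(2n+1)$, the cases $s=1$, $s=-1$ and $s$ noncentral are Mœglin's stable, semi-stable and unstable cases.

**Theorem C.** Let $G$ be split adjoint of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, and let $\varphi\in\Phi_2(G)$ be unramified. Then $\Pi_\varphi$ is Lusztig's unipotent $L$-packet $\{\pi(\varphi,\rho)\}_\rho$, normalized as in [So]. The character $\sum_\rho\dim\rho\cdot\Theta_{\pi(\varphi,\rho)}$ is stable, and it is the only stable combination of the packet up to a scalar.

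The stability of $S_\varphi$ alone follows quickly from [Ha, W] and an argument of Shahidi (Lemma 1). To my knowledge, the exhaustion and uniqueness in Theorems A and B are new for general groups, and Theorem C is new beyond $G_2$.

The proof is a dimension count. Endoscopy produces at least $|\mathcal P(G)|$ independent elliptic characters. Zhu's categorical equivalence, used only as an abstract equivalence, shows that there are at most that many. No compatibility between Zhu's equivalence and the Fargues–Scholze spectral action is needed.

We keep Mœglin's hypothesis that $p$ is large, and we do not compute her explicit functions. The inputs (CF), (SX) and (Z) below are quoted from recent preprints and are not reproved here.

## 2. Results used

Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ with $\ell\ne p$. Let $G(F)_{\rm ell}$ be the strongly regular elliptic set. Let $E(G)$ be the span of the restrictions to $G(F)_{\rm ell}$ of the irreducible characters with unitary central character. It carries the elliptic inner product, for which distinct characters of $A_G(F)$ are declared orthogonal. Let $D(G)$ be Arthur's space of elliptic tempered virtual characters.

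**(H1)** [A93, SS] Restriction $D(G)\to E(G)$ is bijective. The space $D(G)$ has an orthogonal basis consisting of the discrete series characters, which have norm one, and of combinations of non-discrete tempered characters with a common cuspidal support. Characters with different cuspidal supports are orthogonal. If $A_G=1$, the inner product of two characters is the Euler–Poincaré pairing $\operatorname{EP}=\sum(-1)^i\dim\operatorname{Ext}^i$.

**(H2)** [A96, §§3, 6] Averaging over the conjugacy classes in a stable class preserves $E(G)$. It is the orthogonal projection $P$ onto the subspace $E^{\rm st}(G)$ of stable functions. An element of $D(G)$ is stable if and only if its elliptic restriction is.

Let $H$ be an elliptic endoscopic group with a bounded $L$-embedding ${}^LH\to{}^LG$. Transfer sends each stable $f\in D(H)$ into $D(G)$, and
$$|D_G(\delta)|^{1/2}(\operatorname{Tr}f)(\delta)=\sum_\gamma\Delta(\gamma,\delta)\,|D_H(\gamma)|^{1/2}f(\gamma).\tag{1}$$
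Here $D_G,D_H$ are the Weyl discriminants, and $\gamma$ runs over the stable classes of norms of $\delta$. For $H=G^*$ we take $\Delta=1$, and transfer is then a bijective isometry $E^{\rm st}(G^*)\to E^{\rm st}(G)$.

**(H3)** [HC, Ro, Hu] Let $f\in E(G)$, let $X\in\mathfrak g(F)$ be regular elliptic, and let $\varpi$ be a uniformizer. For large $n$, the value $f(\exp\varpi^{2n}X)$ is a polynomial in $q^n$. Its constant term $c(f)$ is independent of $X$. For tempered irreducible $\pi$, we have $c(\Theta_\pi)=\varepsilon_Gd(\pi)$ if $\pi$ is discrete, and $c(\Theta_\pi)=0$ otherwise.

**(W)** [W] For large $p$, projection onto depth zero preserves stable virtual characters of quasi-split groups and commutes with endoscopic transfer. We use this only for unramified $L$-embeddings.

**(FS)** [FS, Theorem I.9.6] The map $\operatorname{FS}$ is compatible with the correspondence for tori, twists, central characters, contragredients, products and normalized parabolic induction. It is also compatible with homomorphisms that induce isomorphisms of adjoint groups.

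**(Ha)** [Ha, Theorems 1.1, 1.4] Projection of virtual characters onto the constituents with a given Fargues–Scholze parameter preserves stability. It commutes with the transfer of stable virtual characters from $G^*$ to an extended pure inner form.

**(CF)** (Cotner–Feng [CF]) Let $G$ be unramified and let $\pi$ be irreducible of depth zero. Then $\operatorname{FS}(\pi)$ is tame, and its restriction to inertia is given by the semisimple class that Deligne–Lusztig theory attaches to a depth-zero type of $\pi$.

We take this formulation and its attribution from [Fu26, §1], which also gives a different, conditional proof. It is stated there modulo $\ell$. The complex version follows by reduction modulo a large $\ell$, since $\operatorname{FS}$ is compatible with reduction and independent of $\ell$ [Sch].

**(SX)** [SX, Theorem 1(c)–(f), for the trivial enhancement] Let $G$ be unramified and $\varphi\in\Phi_2(G)$. There is a depth-zero discrete series of $G(F)$ whose cuspidal support $(M,\sigma)$ has the following property. The representation $\sigma$ lies in the Deligne–Lusztig packet of a tame discrete parameter $\lambda_M:W_F\to{}^LM$ whose image in ${}^LG$ is $\lambda_\varphi$. In particular, $\lambda_M$ gives the central character and the Deligne–Lusztig class of $\sigma$.

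**(So)** [So, Theorem 1] Let $K$ be unramified with $A_K=1$, and put $A_\varphi=\pi_0(Z_\varphi)$. The tempered unipotent irreducible representations of $K_b(F)$ are the $\pi(\varphi,\rho)$, where $\varphi$ is bounded and unramified, $\rho\in\operatorname{Irr}A_\varphi$, and $Z(\hat K)^\Gamma$ acts on $\rho$ by $b$. If $\varphi$ factors through a Levi subgroup ${}^LM$, parabolic induction corresponds to induction from the subgroup $A_\varphi^M\subset A_\varphi$.

In [So], enhancements are defined using the preimage in $\hat K_{\rm sc}$ of the image of $Z_\varphi$ in $\hat K_{\rm ad}$. To pass to that convention, extend $b$ to $Z(\hat K)$, extend $\rho$ accordingly to $Z_\varphi Z(\hat K)$, and pull back. Up to a twist by a character, this identifies the two kinds of enhancement, compatibly with restriction to Levi subgroups.

**(Z)** [Z] Let $K$ be unramified and let $?\in\{\rm tame,unip\}$. There is a compactly generated category $\mathcal C^?_K=\operatorname{Shv}^?(\operatorname{Isoc}_K)$ and an equivalence
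$$\mathcal C_K^?\simeq\operatorname{IndCoh}(\operatorname{Loc}^?_K).$$
Here $\operatorname{Loc}_K^?$ is the stack over $\overline{\mathbb Q}_\ell$ of tame parameters, respectively of parameters with unipotent inertia.

The category $\mathcal C_K^?$ is glued semi-orthogonally from the derived categories of depth-zero, respectively unipotent, representations of the groups $K_b(F)$, for $b$ in the Kottwitz set $B(K)$. The gluing functors $i_b^*\dashv i_{b*}$ and $i_{b!}\dashv i_b^!$ preserve compact objects. A compact object $Y$ is a finite successive extension of the objects $i_{b!}i_b^*Y$. The basic strata are closed and lie in distinct connected components.

## 3. Blocks

For a semisimple parameter $\lambda$, let $E_\lambda(G)\subset E(G)$ be spanned by the depth-zero irreducible characters with unitary central character and parameter $\lambda$. By (H1), these spaces are mutually orthogonal, and each is spanned by part of the basis in (H1). Their sum is the depth-zero subspace $E_0(G)$.

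Each $E_\lambda(G)$ is finite-dimensional. Indeed, $\lambda$ fixes the character of $A_G(F)$, there are finitely many depth-zero Bernstein components, and each contains finitely many basis elements with a given character of $A_G(F)$.

Put $S_\lambda=\sum d(\pi)\Theta_\pi$, summed over the depth-zero discrete series with parameter $\lambda$.

**Lemma 1.** The projection $P$ preserves $E_\lambda(G)$, and $S_\lambda$ is stable. For $f\in E_\lambda(G)$,
$$c(f)=c(Pf)=\varepsilon_G\langle f,S_\lambda\rangle.\tag{2}$$

*Proof.* On $D(G)$, the orthogonal projection onto $E_\lambda(G)$ discards the constituents of positive depth or of parameter different from $\lambda$. It preserves stability by (W) and (Ha). To apply (W) when $G$ is not quasi-split, first write a stable element as a transfer from $G^*$. Being self-adjoint, this projection commutes with $P$.

The stable conjugates of $\exp\varpi^{2n}X$ are the elements $\exp\varpi^{2n}X'$ with $X'$ stably conjugate to $X$. Hence $c\circ P=c$. The equality $c(f)=\varepsilon_G\langle f,S_\lambda\rangle$ holds on the basis of (H1), by (H3). So $S_\lambda$ is orthogonal to $\ker P\cap E_\lambda(G)$, and it is stable by (H2). ∎

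This use of formal degrees goes back to Shahidi [Sh, §9]; see also [Va].

Let $\Lambda(G)$ be the set of Fargues–Scholze parameters of depth-zero discrete series, and let $\Lambda'(G)=\{\lambda_\varphi:\varphi\in\Phi_2(G)\}$. We will prove three properties:

- **(Ex)** $\Lambda'(G)\subset\Lambda(G)$.
- **(Di)** $\Lambda(G)\subset\Lambda'(G)$.
- **(In)** For every $\lambda$, the form $c$ is injective on $E^{\rm st}_\lambda(G)$.

They imply Theorem A(1)–(3). Indeed, (In) and (2) give $E_\lambda^{\rm st}(G)=\mathbb CS_\lambda$ for every $\lambda$, and $S_\lambda\neq0$ exactly when $\lambda\in\Lambda(G)$. The unstable part of $E_\lambda(G)$ is then the orthogonal complement of $S_\lambda$.

## 4. Changing the centre

**Lemma 2.** Let $G_1\subset G_2$ have the same derived group. Each of (Ex) and (Di) holds for $G_1$ if and only if it holds for $G_2$. Moreover, (In) for $G_2$ implies (In) for $G_1$.

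*Proof.* Put $C=G_2/G_1$ and $Z=Z(G_2)^\circ$. The dual map $\operatorname{pr}:{}^LG_2\to{}^LG_1$ has kernel the central torus $\hat C$. The subgroup $Z(F)G_1(F)$ has finite index in $G_2(F)$. As $p$ is large, the map $Z(F)_{0+}\to C(F)_{0+}$ is onto, and the Moy–Prasad groups satisfy
$$G_2(F)_{x,0+}=Z(F)_{0+}\,G_1(F)_{x,0+},\qquad G_2(F)_{x,0+}\cap G_1(F)=G_1(F)_{x,0+}.$$
Let $\mathfrak X$ be the group of unitary depth-zero characters of $C(F)$. Twisting by $\mathfrak X$ preserves $\Lambda(G_2)$ and $\Lambda'(G_2)$. We make three observations.

(a) *Two semisimple parameters of $G_2$ with the same projection, whose associated characters of $Z(F)$ are unitary of depth zero, differ by a twist from $\mathfrak X$.* After conjugation they differ by a cocycle with values in $\hat C$. The corresponding character of $C(F)$ is unitary of depth zero on $Z(F)$, so it lies in $\mathfrak X$.

(b) *Every depth-zero irreducible representation $\pi_1$ of $G_1(F)$ with unitary central character occurs in a representation of $G_2(F)$ of the same kind.* Extend $\pi_1$ to $Z(F)G_1(F)$ by a unitary character of $Z(F)$ trivial on $Z(F)_{0+}$. Then take an irreducible constituent of the induced representation.

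Restriction to $G_1(F)$ preserves depth zero, and it preserves and reflects square-integrability. So (FS) gives $\operatorname{pr}\Lambda(G_2)=\Lambda(G_1)$.

(c) *We have $\operatorname{pr}\Lambda'(G_2)=\Lambda'(G_1)$.* A parameter is discrete if and only if its projection is, so we need only lift $\varphi\in\Phi_2(G_1)$. Its restriction to $W_F$ is given by the image $t$ of a generator of tame inertia and the image $u$ of a Frobenius element $\mathrm{Fr}$. They satisfy $utu^{-1}=t^q$.

Lift $t$ and $u$. The endomorphism $z\mapsto\mathrm{Fr}(z)z^{-q}$ of $\hat C$ is an isogeny, so we can correct the lift of $t$ to preserve the relation. This lift is semisimple, and the relation forces it to have finite order prime to $p$. The homomorphism from $SL_2(\mathbb C)$ lifts uniquely, and by uniqueness it commutes with the other two lifts. An unramified twist through $\hat C$ makes the central character unitary, and the lifted parameter is then bounded.

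The assertions on (Ex) and (Di) follow from (a), (b) and (c).

Now assume (In) for $G_2$, and let $f\in E_\lambda^{\rm st}(G_1)$ satisfy $c(f)=0$. Being stable, $f$ is invariant under conjugation by $G_2(F)$. Averaging and using (b), we can write $f$ as a combination of restrictions of depth-zero irreducible characters of $G_2(F)$ whose parameters project to $\lambda$. Twisting by $\mathfrak X$ does not change these restrictions. So by (a), $f=\operatorname{Res}f_2$ with $f_2\in E_{\lambda_2}(G_2)$ for a single $\lambda_2$.

Restriction commutes with $P$. Indeed, the conjugacy classes in a stable class with centralizer $T_i\subset G_i$ are indexed by the image of $H^1(F,T_{\rm sc})$ in $H^1(F,T_i)$. The map between these two images is a surjective homomorphism. Hence $f=\operatorname{Res}Pf_2$. Since $c(Pf_2)=c(f)=0$, we get $Pf_2=0$ and $f=0$. ∎

**Lemma 3.** Every $G$ embeds in a group $\tilde G$ with the same derived group and connected centre. If $A_G=1$, one can take $A_{\tilde G}=1$.

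*Proof.* Embed $Z(G)$ in an unramified torus $Z'$ and put $\tilde G=(G\times Z')/Z(G)$. Suppose $A_G=1$. Then the Frobenius invariants of $X^*(Z(G))$ are torsion. So $N=1+\mathrm{Fr}+\dots+\mathrm{Fr}^{m-1}$ kills $X^*(Z(G))$ for sufficiently divisible $m$. Thus $X^*(Z(G))$ is a quotient of some $(\mathbb Z[\mathrm{Fr}]/N)^r$, which is the character lattice of an anisotropic unramified torus. ∎

**Lemma 4.** Property (In) for $G$ follows from (In) for the group $G'$ constructed below, which has $A_{G'}=1$.

*Proof.* Let $G\to A'$ be the quotient onto the split torus with character group $X^*(G)^\Gamma$. Its kernel is connected. So $G^\sharp=G\times_{A'}G$ is connected, and its maximal split central torus is the diagonal copy of $A_G$. Put $G'=G^\sharp/A_G$. Then $A_{G'}=1$, and $G'(F)=G^\sharp(F)/A_G(F)$ by Hilbert 90.

Let $f\in E_\lambda^{\rm st}(G)$ satisfy $c(f)=0$. Write $f$ as a combination of tempered characters with parameter $\lambda$. Then $\bar f$ is a combination of their contragredients. The function
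$$f'(\gamma_1,\gamma_2)=f(\gamma_1)\overline{f(\gamma_2)}$$
descends to a stable element of $E_0(G')$.

By (FS), all its constituents have the same parameter as representations of $G^\sharp(F)$. They then have the same parameter $\lambda'$ for $G'$, because $\hat G^\sharp=\hat G'\cdot Z(\hat G^\sharp)^\Gamma$. Hence $f'\in E^{\rm st}_{\lambda'}(G')$. Also $c(f')=|c(f)|^2=0$, so $f'=0$.

Characters are locally constant on the regular set, so $f'$ vanishes at all regular elliptic elements. Evaluating at $(\gamma,\gamma)$ gives $|f(\gamma)|^2=0$. ∎

## 5. The lower bound

**Proposition 5.** Property (Ex) holds for unramified $G$. Consequently $\dim E_0^{\rm st}(G)\ge|\Phi_2(G)|$.

*Proof.* By Lemmas 2 and 3 we may assume that $G$ has connected centre. Given $\varphi$, take $M,\sigma,\lambda_M$ as in (SX). By compatibility with parabolic induction, it suffices to show that $\operatorname{FS}(\sigma)=\lambda_M$.

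Let $t$ and $u$ be the images under $\lambda_M$ of the tame generator and of Frobenius. The centre of $M$ is connected, so $\hat M_{\rm der}$ is simply connected and $Z_{\hat M}(t)$ is connected. An automorphism of a nontrivial connected semisimple group has a fixed subgroup of positive dimension. Since $\lambda_M$ is discrete, $Z_{\hat M}(t)$ must therefore be a maximal torus $\hat T$.

By (CF), after conjugation $\operatorname{FS}(\sigma)$ agrees with $\lambda_M$ on inertia. It then sends Frobenius to $xu$ with $x\in\hat T$. The two parameters are conjugate if $x$ is trivial in the torus $\hat T/(1-\operatorname{Ad}u)\hat T$, whose character group is $X^*(\hat T)^u$.

The subgroup $X^*(\hat M)^\Gamma=X_*(A_M)$ of $X^*(\hat T)^u$ is saturated. It has finite index, by discreteness, so it is the whole group. Finally, $x$ is trivial on this group, because both parameters give the central character of $\sigma$ on $A_M(F)$.

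The dimension bound follows from Lemma 1. ∎

## 6. The upper bound

Call an object $X$ of a compactly generated $\mathbb C$-linear stable category $\mathcal C$ *finite* if it is compact and if $R\mathrm{Hom}(X,Y)$ and $R\mathrm{Hom}(Y,X)$ have finite total dimension for every compact $Y$. Let $e(\mathcal C)$ be the rank of the Euler form
$$\chi(Y,X)=\sum_i(-1)^i\dim\operatorname{Ext}^i(Y,X)$$
on finite objects. This rank is invariant under equivalences and additive over finite products.

Write $E_{\rm tame}=E_0$, and let $E_{\rm unip}$ be the subspace spanned by unipotent characters.

**Lemma 6.** Let $K$ be unramified and $?\in\{\rm tame,unip\}$. If $A_K\ne1$, then $e(\mathcal C^?_K)=0$. If $A_K=1$, then
$$e(\mathcal C_K^?)=\sum_{b\in H^1(F,K)}\dim E_?(K_b).$$

*Proof.* We use three facts about the derived category of smooth representations of a reductive $p$-adic group. Recall that its compact objects are the bounded complexes with finitely generated cohomology.

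(i) A representation of finite length is a finite object. Its Ext groups to and from a compact object vanish in almost all degrees. They are finitely generated over the Bernstein centre and killed by an ideal of finite codimension.

(ii) A compact object with finite-dimensional endomorphism algebra has cohomology of finite length. The cohomology is finitely generated, and the centre acts on it through a finite-dimensional quotient.

(iii) If the group has a nontrivial split central torus, then $\operatorname{EP}(\pi,\pi')=0$ for $\pi,\pi'$ of finite length. A finite resolution of $\pi$ by finitely generated projectives shows that $\operatorname{EP}(\pi,\pi'\otimes\eta)$ does not depend on the unramified character $\eta$. For generic $\eta$ it vanishes, because the central characters differ.

Let $X,Y\in\mathcal C_K^?$ be finite. The objects $i_b^*Y$ and $i_b^!X$ are compact, and
$$\operatorname{End}(i_b^*Y)=\operatorname{Hom}(Y,i_{b*}i_b^*Y),\qquad\operatorname{End}(i_b^!X)=\operatorname{Hom}(i_{b!}i_b^!X,X)$$
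are finite-dimensional. By (ii), both objects have cohomology of finite length. The filtration of $Y$ in (Z) gives
$$\chi(Y,X)=\sum_{b\in B(K)}\operatorname{EP}(i_b^*Y,i_b^!X).$$
If $b$ is not basic, its Newton cocharacter gives a nontrivial split central torus in $K_b$, so its term vanishes by (iii). If $A_K\ne1$, every term vanishes. If $A_K=1$, the basic elements form $H^1(F,K)$, and (H1) gives the inequality $\le$.

Conversely, for basic $b$ the functor $i_{b*}=i_{b!}$ is fully faithful. By (i) and adjunction, it sends representations of finite length to finite objects. The images for distinct basic $b$ are orthogonal. This gives the inequality $\ge$. ∎

Let $\mathcal P^{\rm ur}(K)\subset\mathcal P(K)$ consist of the pairs with $\varphi$ unramified.

**Lemma 7.** For unramified $K$, we have $e(\mathcal C_K^{\rm unip})\le|\mathcal P^{\rm ur}(K)|$.

*Proof.* We may assume $A_K=1$. By (H1) and (So), the space $\bigoplus_bE_{\rm unip}(K_b)$ is the sum, over bounded unramified $\varphi$, of the images of the linear maps
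$$\{\text{class functions on }A_\varphi\}\to\bigoplus_bE(K_b),\qquad\operatorname{tr}\rho\mapsto\Theta_{\pi(\varphi,\rho)}.$$
Properly induced characters vanish on the elliptic set. So this map kills every class function supported on the conjugates of the subgroups $A_\varphi^M$ with $M$ proper. Its rank is therefore at most the number of conjugacy classes of $A_\varphi$ that meet none of these subgroups.

Represent such a class by a semisimple $s\in Z_\varphi$. Suppose that the centralizer of $s$ in $Z_\varphi$ were infinite. Being reductive, it would contain a nontrivial torus. The centralizer of this torus in ${}^LK$ would be a Levi subgroup containing $s$ and the image of $\varphi$. It would be proper, since $Z(\hat K)^\Gamma$ is finite. This contradicts the choice of the class.

Hence $(\varphi,s)\in\mathcal P^{\rm ur}(K)$. Distinct classes give non-conjugate pairs. Now apply Lemma 6. ∎

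**Proposition 8.** If $G$ is unramified with connected centre and $A_G=1$, then
$$\sum_{b\in H^1(F,G)}\dim E_0(G_b)\le|\mathcal P(G)|.$$

*Proof.* We use the standard reduction to the centralizer of inertia (compare [DHKM]). In Weil–Deligne form, $\operatorname{Loc}^{\rm tame}_G$ is the quotient by $\hat G$ of the scheme of triples $(t,u,N)$ satisfying
$$utu^{-1}=t^q,\qquad\operatorname{Ad}(t)N=N,\qquad\operatorname{Ad}(u)N=qN.$$
Here $t\in\hat G$ has finite order prime to $p$, $u\in\hat G\rtimes\mathrm{Fr}$, and $N\in\operatorname{Lie}\hat G$. This stack is a finite disjoint union of open and closed pieces, indexed by the conjugacy class of $t$.

Fix $t$. Its centralizer $\hat G_t$ is connected, since $\hat G_{\rm der}$ is simply connected. The possible $u$ form a coset $\hat G_tu_t$. They normalize $\hat G_t$, because $t$ and $t^q$ generate the same group. Choose $u_t$ preserving a pinning of $\hat G_t$. It acts on the maximal torus through the product of a Weyl group element and Frobenius, so it induces a pinned automorphism of finite order. This makes $\hat G_t$ the dual of an unramified group $G_t$.

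Writing $u=hu_t$ identifies the piece indexed by $t$ with $\operatorname{Loc}^{\rm unip}_{G_t}$. The same substitution gives $\mathcal P(G)=\bigsqcup_t\mathcal P^{\rm ur}(G_t)$. Applying (Z) to $G$ and to each $G_t$, we obtain
$$\mathcal C_G^{\rm tame}\simeq\prod_t\mathcal C_{G_t}^{\rm unip}.$$
Now apply $e$ and use Lemmas 6 and 7. ∎

## 7. The count, and the proof of Theorem B

In this section $G$ is unramified with connected centre and $A_G=1$.

For semisimple $s\in\hat G$, let $\hat H_s$ and $\mathcal H_s$ be its centralizers in $\hat G$ and ${}^LG$. The group $\hat H_s$ is connected. Let $\mathcal S$ be a set of representatives of the classes of those $s$ for which $\mathcal H_s\to W_F$ is onto and $Z(\hat H_s)^{\mathcal H_s}$ is finite.

For $s\in\mathcal S$, choose an element of $\mathcal H_s$ above Frobenius that preserves a pinning of $\hat H_s$. This identifies $\mathcal H_s$ with the $L$-group of an unramified elliptic endoscopic group $H_s$ with $A_{H_s}=1$. The resulting $L$-embedding is unramified. It is bounded because $Z(\hat H_s)^\Gamma$ is finite. For central $s$ we have $H_s=G$, and we use the identity embedding.

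A pair $(\varphi,s)$ lies in $\mathcal P(G)$ exactly when $\varphi$ is a tame parameter into $\mathcal H_s$ with finite centralizer in $\hat H_s$. Therefore
$$\mathcal P(G)=\bigsqcup_{s\in\mathcal S}\Phi_2(H_s).\tag{3}$$

Let $\delta^*\in G(F)_{\rm ell}$ have centralizer $T$. Consider the pairs $(b,\delta)$, where $\delta$ is a conjugacy class in $G_b(F)$ stably conjugate to $\delta^*$. They are in bijection with $H^1(F,T)$ through $\operatorname{inv}(\delta^*,\delta)$. The group $H^1(F,T)$ is dual to the finite group $\hat T^\Gamma$.

A norm $\gamma\in H_s(F)$ of $\delta^*$ gives an isomorphism $T_\gamma\cong T$ taking $\gamma$ to $\delta^*$. Hence it gives an embedding $j:\hat T\to\hat H_s$, up to $\hat H_s$-conjugacy. Put $\kappa(s,\gamma)=j^{-1}(s)\in\hat T^\Gamma$.

Fix a transfer factor $\Delta$ for $(H_s,G)$, equal to $1$ if $s$ is central. With the appropriate sign convention for the pairing,
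$$\Delta_b(\gamma,\delta)=\Delta(\gamma,\delta^*)\,\langle\operatorname{inv}(\delta^*,\delta),\kappa(s,\gamma)\rangle\tag{4}$$
is a transfer factor for $(H_s,G_b)$ [Kal, §2]. By (H2) and (W), we obtain a linear map
$$\operatorname{Tr}:\bigoplus_{s\in\mathcal S}E_0^{\rm st}(H_s)\longrightarrow\bigoplus_bE_0(G_b).$$

**Lemma 9.** The map $\operatorname{Tr}$ is injective.

*Proof.* This is the usual Fourier inversion of endoscopy. Fix $\delta^*$. We claim that $\kappa(s,\gamma)$ determines $s$ and the stable class of $\gamma$.

Suppose that $(s,\gamma)$ and $(s',\gamma')$ give the same $\kappa$. The associated embeddings satisfy $j'=\operatorname{Ad}(g)\circ j$ for some $g\in\hat G$. Then $s'=gsg^{-1}$, so $s'=s$ and $g\in\hat H_s$. Thus the isomorphism $T_\gamma\cong T\cong T_{\gamma'}$ is induced by conjugation in $H_s(\bar F)$. This proves the claim.

Suppose $\operatorname{Tr}((f_s)_s)=0$. By (1) and (4), the function
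$$\sum_{s,\gamma}\Delta(\gamma,\delta^*)\,|D_{H_s}(\gamma)|^{1/2}f_s(\gamma)\,\langle\,\cdot\,,\kappa(s,\gamma)\rangle$$
vanishes on $H^1(F,T)$. The characters occurring here are distinct, so each $f_s(\gamma)$ is zero. As $G$ is quasi-split, every strongly $G$-regular elliptic $\gamma\in H_s(F)$ is a norm of some $\delta^*$. Such $\gamma$ are dense in the elliptic set, so $f_s=0$. ∎

Apply (3), Proposition 5 for each $H_s$, Lemma 9 and Proposition 8, in that order:
$$|\mathcal P(G)|=\sum_s|\Phi_2(H_s)|\ \le\ \sum_s\dim E_0^{\rm st}(H_s)\ \le\ \sum_b\dim E_0(G_b)\ \le\ |\mathcal P(G)|.\tag{5}$$
The sum over $b$ is finite, so equality holds throughout. Hence the $S_\varphi^{H_s}$ form a basis of $E_0^{\rm st}(H_s)$ for each $s$, and $\operatorname{Tr}$ is bijective.

Put $\Theta_{\varphi,s}=\operatorname{Tr}S_\varphi^{H_s}$. For central $s$, the factor (4) equals $b(s)$. For noncentral $s$, we have $\kappa(s,\gamma)\notin Z(\hat G)^\Gamma$. So this character is nontrivial on $\ker(H^1(F,T)\to H^1(F,G))$, and its sum over each coset of the kernel is zero. These cosets are the stable classes in the groups $G_b(F)$. This proves Theorem B. ∎

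## 8. Proof of Theorem A

*Step 1: connected centre and $A_G=1$.* Suppose first that $G$ is quasi-split. The term $s=1$ of (5) shows that $E_\lambda^{\rm st}(G)$ is the line $\mathbb CS_\lambda$ for $\lambda\in\Lambda'(G)$, and is zero otherwise. The form $c$ is nonzero on each of these lines, by (2).

Every inner form of $G$ is some $G_b$, because $H^2(F,Z(G))=0$ for the anisotropic torus $Z(G)$. By (H2), (W) and (Ha), transfer identifies $E^{\rm st}_\lambda(G)$ with $E^{\rm st}_\lambda(G_b)$. It preserves $c$. With Lemma 1, this gives (Ex), (Di) and (In) for all $G_b$.

*Step 2: $A_G=1$.* The three properties follow from Step 1 and Lemmas 2 and 3.

*Step 3: arbitrary $G$.* Properties (Ex) and (Di) pass from $G_{\rm der}$ to $G$ by Lemma 2. Property (In) follows from Step 2 and Lemma 4. This proves parts (1)–(3).

*Step 4: part (4).* Take $G\subset\tilde G$ as in Lemma 3, and lift $\varphi$ to $\tilde\varphi\in\Phi_2(\tilde G)$. Since $\tilde G$ has connected centre, it is an extended pure inner form of $\tilde G^*$. By (W) and (Ha), transfer matches the lines spanned by $S_{\tilde\varphi}$ on these two groups.

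The restrictions of these characters to $G^*$ and $G$ are stable and lie in the block $\lambda_\varphi$. They are nonzero, because $c$ does not vanish on them. So transfer maps $\mathbb CS_\varphi^{G^*}$ onto $\mathbb CS_\varphi^G$.

Transfer is an isometry preserving $c$. It therefore matches the vectors that represent $c$ on the two lines. By (2), these vectors are $\varepsilon_{G^*}S^{G^*}_\varphi$ and $\varepsilon_GS_\varphi^G$. By (H1) and (H2), the identity holds at all strongly regular elements.

Only finitely many auxiliary root data occur in the proof, and they depend only on the root datum of $G$ with its Frobenius action. So a single lower bound on $p$ suffices. ∎

By part (2), the $\Pi_\varphi$ are exactly the minimal supports of nonzero stable combinations of depth-zero discrete series. Thus the partition is intrinsic. For $SO(2n+1)$ it is the partition into the usual endoscopic packets.

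## 9. Proof of Theorem C

We first bound the denominators of $P$. The idea of expressing stable averaging through Hecke operators is from [Fu25, Ha].

**Lemma 10.** Let $K$ be split, adjoint and simple. There is an integer $N\ge1$, depending only on the root system, with the following property. If $\pi,\pi'$ lie in one packet $\Pi_\varphi$, then $d(\pi)/d(\pi')=a/a'$ with integers $1\le a,a'\le N$.

*Proof.* Let $V$ be the adjoint representation of $\hat K$. For $\gamma\in K(F)_{\rm ell}$ with centralizer $T$, put
$$(\mathcal Tf)(\gamma)=\sum_{\nu\in X_*(T)}\dim V[\nu]\;f(\gamma_\nu).$$
Here $\gamma_\nu$ is the stable conjugate of $\gamma$ whose invariant is the image of $\nu$ in $X_*(T)_\Gamma=H^1(F,T)$. By [HKW, Theorem 6.5.2], the operator $\mathcal T$ preserves the $\mathbb Z$-span of the irreducible characters in $E(K)$. The sign in that theorem is $+1$, because the weights of $V$ lie in the coroot lattice of $K$.

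On each stable class, $\mathcal T$ is a convolution operator. Its eigenvalue on the character $\kappa\in\hat T^\Gamma/Z(\hat K)$ is $\operatorname{tr}(\kappa|V)$. The group $\Gamma$ acts on $\hat T$ through the Weyl group of the connected group $Z_{\hat K}(\kappa)$. Since $T$ is anisotropic, this centralizer is semisimple.

There are finitely many conjugacy classes of elements $\kappa$ with semisimple centralizer. They have finite order, and they are permuted by $\kappa\mapsto\kappa^n$ for $n$ prime to their orders. Let $Q$ be the monic polynomial whose roots are the distinct values $\operatorname{tr}(\kappa|V)$ for noncentral $\kappa$ of this kind. Then $Q\in\mathbb Z[x]$, $Q(\dim V)\ne0$, and
$$Q(\mathcal T)=Q(\dim V)\,P.$$
Put $N=|Q(\dim V)|$. By (H1), $N\langle P\Theta_\pi,\Theta_{\pi'}\rangle$ is an integer. By Theorem A,
$$\langle P\Theta_\pi,\Theta_{\pi'}\rangle=\frac{d(\pi)d(\pi')}{\sum_{\pi''\in\Pi_\varphi}d(\pi'')^2}\in(0,1].$$
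Divide this by the same expression for the pair $(\pi',\pi')$. ∎

We need three more published facts about the unipotent correspondence $\pi\mapsto\varphi_\pi$.

- **(U1)** It is compatible with cuspidal support, products, weakly unramified twists, and pullback from the quotient by a split central torus. Discrete series have bounded discrete parameters. For split groups and discrete $\varphi$, the representation $\pi(\varphi,1)$ is Iwahori-spherical and essentially square-integrable [So, FOS22].
- **(U2)** For split adjoint groups, $d(\pi(\varphi,\rho))$ equals $\dim\rho\cdot|Z_\varphi|^{-1}|\gamma(0,\operatorname{Ad}\varphi)|$, up to a factor independent of $(\varphi,\rho)$. There are finitely many unramified discrete $\varphi$. Each $\gamma(0,\operatorname{Ad}\varphi)$ is a real rational function of $q^{1/2}$, independent of $F$ [Re, FOS22].
- **(U3)** Let $\sigma$ be a supercuspidal unipotent representation of a simple adjoint group, and let $\psi$ be unramified and discrete. If $\gamma(0,\operatorname{Ad}\psi)/\gamma(0,\operatorname{Ad}\varphi_\sigma)$ is a rational constant as a function of $q$, then $\psi$ is a weakly unramified twist of $\varphi_\sigma$ ([Re], [FOS20, Theorem 1]).

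We claim that $\operatorname{FS}(\pi)=\lambda_{\varphi_\pi}$ for every irreducible unipotent representation $\pi$ of $G(F)$.

A Levi subgroup $M$ of $G$ has split connected centre. So each supercuspidal unipotent representation of $M(F)$ is an unramified twist of one pulled back from $M_{\rm ad}(F)$. By (FS) and (U1), it suffices to prove the claim for a supercuspidal unipotent representation $\sigma$ of a simple factor $K$ of some $M_{\rm ad}$.

The type of $K$ is $A_n$, $B_2$, $B_3$, $C_3$, $D_n$ with $n\le7$, or exceptional. The affine Dynkin diagrams show that the reductive quotient at a non-hyperspecial vertex has a split factor of type $A$, $B_4$ or $D_8$. Such finite groups have no cuspidal unipotent representation. So $\sigma$ is compactly induced from a hyperspecial subgroup. It is therefore fixed by all weakly unramified twists, and so is $\varphi_\sigma$.

By Theorem A, $\sigma\in\Pi_\psi$ for some $\psi\in\Phi_2(K)$. By (CF), $\psi$ is unramified. The Iwahori-spherical representation $\pi(\psi,1)$ also lies in $\Pi_\psi$, by (FS) and (U1). By Lemma 10 and (U2), the value at $q$ of
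$$\gamma(0,\operatorname{Ad}\psi)\,/\,\gamma(0,\operatorname{Ad}\varphi_\sigma)$$
lies in a finite subset of $\mathbb Q$ that does not depend on $F$.

There are finitely many such ratios of $\gamma$-factors. A nonconstant one takes values in a given finite set for only finitely many $q$. Since $p$ is large, our ratio is constant. By (U3) and the invariance of $\varphi_\sigma$ under twists, $\psi=\varphi_\sigma$. This proves the claim.

Now let $\varphi\in\Phi_2(G)$ be unramified. By (CF), every member of $\Pi_\varphi$ is unipotent. By the claim, $\Pi_\varphi$ is exactly Lusztig's packet. By (U2), $S_\varphi$ is proportional to $\sum_\rho\dim\rho\cdot\Theta_{\pi(\varphi,\rho)}$. Theorem A(3) completes the proof. ∎
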